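\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Vor}{\mathrm{Vor}}
\newcommand{\VC}{\mathrm{VC}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\hcp}{\mathrm{hcp}}
\newcommand{\fcc}{\mathrm{fcc}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{The Kelvin Problem for Wet Foams near Close Packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kelvin's problem for wet foams asks for the least mean surface area of a packing of $\R^3$ by sets of equal volume that leave a prescribed fraction $\phi$ of space uncovered. If $\phi\geq\phi_0=1-\pi/\sqrt{18}$, the sets can be balls. We solve the problem for every $\phi$ in an interval $(\phi_1,\phi_0)$, with no assumption on the shape or arrangement of the sets. The minimum is attained by a foam with the symmetry of the hexagonal close packing, slightly compressed along its axis, and this foam is the only periodic minimizer. It also determines, up to a term of order $N^{2/3}$, the least energy of a cluster of $N$ equal bubbles with an unpenalized liquid region. Finally, we compute the expansion of the minimum as $\phi\uparrow\phi_0$.
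\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
In 1887 Kelvin asked how to divide space into cells of equal volume with the least area \cite{Tho}. The planar version was settled by Hales \cite{Hal01}. In $\R^3$, Kelvin's candidate was improved by Weaire and Phelan \cite{WP}, and optimality results concern restricted classes of cells, such as parallelohedra; see \cite{HS}.

A physical foam also contains liquid, and its structure depends on the liquid fraction $\phi$ \cite{WH}. In the standard model, each bubble pays for its own perimeter and the liquid occupies the rest of space at no cost. The local structure of minimizers has been studied in detail. In the plane it was described by Brakke and Morgan \cite{BM} and, for unequal surface tensions, by Novack \cite{Nov}, whose formulation is our starting point. Regularity in higher dimensions is treated in \cite{MNR1,Wel}, and the limit of vanishing liquid in the related soap film model of \cite{KMS} is treated in \cite{MNR2}. These results do not say which arrangement of many bubbles is best.

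That question has been examined in the physics literature by comparing candidates. Morse and Witten \cite{MW} derived the response of a bubble to small contact forces, and Lacasse, Grest and Levine \cite{LGL} computed the energies of several lattices. The work closest to ours is by Whyte, Weaire, Drenckhan and Hutzler \cite{WWDH}, who argued that the hexagonal close-packed (hcp) foam has lower energy than the face-centered cubic (fcc) one.

Here we compare the hcp foam with all competitors. We prove that it is exactly optimal on an interval of liquid fractions, beginning where the bubbles are first forced to deform. To our knowledge, a minimizer had not been identified for any liquid fraction at which the bubbles cannot be round.

\subsection{Statement of the problem}
Let $\omega=4\pi/3$. A \emph{periodic foam} is a family of essentially disjoint bounded sets of finite perimeter and volume $\omega$, called bubbles, which is invariant under a lattice of translations of $\R^3$. The bubbles need not be connected. If a period cell $T$ carries $N$ bubbles $E_1,\dots,E_N$, the \emph{liquid fraction} and the \emph{mean area} are
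\[
1-\frac{N\omega}{|T|}\qquad\text{and}\qquad \frac1N\sum_{i=1}^NP(E_i)\,.
\]
We minimize the mean area at given liquid fraction, allowing any lattice and any $N$.

We also consider the problem of \cite{Nov} in $\R^3$, which involves no periodicity. A \emph{cluster} is a partition $(S_0,S_1,\dots,S_N,G)$ of $\R^3$ into sets of finite perimeter, where $S_0$ is the exterior and $G$ is the liquid. Set
\begin{equation}\label{cluster problem}
\mathcal F(N,\delta)=\inf\Big\{\sum_{i=0}^NP(S_i):\ |S_1|=\dots=|S_N|=\omega,\ |G|\leq\delta\Big\}\,.
\end{equation}

To describe the minimizers, let $\ell=(\ell',\ell'')$ be close to $(2,2)$. Let $Y_\ell\ni0$ be the stack $\dots ABAB\dots$ of horizontal triangular lattices of side $\ell'$ in which each point is at distance $\ell''$ from three points of each adjacent layer. Thus $Y:=Y_{(2,2)}$ is the hexagonal close packing. Let $\Gamma_0$ be the group of symmetries of $Y_\ell$ that fix $0$. A \emph{hexagonal foam} is a periodic foam formed by the images of one $\Gamma_0$-invariant bubble under all symmetries of some $Y_\ell$.

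\subsection{Main results}
Let $\phi_0=1-\pi/\sqrt{18}$.

\begin{theorem}[Optimality of the Hexagonal Foam]\label{main theorem}
There exists $\phi_1<\phi_0$ such that for every $\phi\in(\phi_1,\phi_0)$ there is a hexagonal foam $\E_\phi$, with liquid fraction $\phi$ and bubble $E_\phi$, having the following property. Every periodic foam with liquid fraction at most $\phi$ has mean area at least $P(E_\phi)$, and equality holds only if it is congruent to $\E_\phi$ up to null sets.
\end{theorem}

\begin{theorem}[Energy of Large Clusters]\label{cluster theorem}
If $\phi\in(\phi_1,\phi_0)$, $N\geq1$, and $\delta=N\omega\phi/(1-\phi)$, then, with an absolute constant $C$,
\[
N\,P(E_\phi)\leq\mathcal F(N,\delta)\leq N\,P(E_\phi)+CN^{2/3}\,.
\]
\end{theorem}

\begin{theorem}[Expansion at Close Packing]\label{expansion theorem}
Let $\kappa_{\hcp}=72\pi e^{-9/2}(11^5/54^3)^{1/6}$. There is a parameter $f=f(\phi)>0$, tending to $0$ as $\phi\uparrow\phi_0$, such that
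\begin{align*}
\frac{\phi_0-\phi}{1-\phi}&=\frac{3f}{4\pi}\Big(\log\frac{\kappa_{\hcp}}f-\frac12\Big)+o(f)\,,&
P(E_\phi)&=4\pi+\frac{3f^2}{2\pi}\Big(\log\frac{\kappa_{\hcp}}f-1\Big)+o(f^2)\,,
\end{align*}
and the two lengths of $\E_\phi$ satisfy $\ell'-\ell''=\frac f{6\pi}\log(11^5/54^3)+o(f)$. In particular,
\[
P(E_\phi)-4\pi\sim\frac{48}{\pi}\,\frac{(\phi_0-\phi)^2}{|\log(\phi_0-\phi)|}\,.
\]
\end{theorem}

\begin{remark}[Relation to the Kepler conjecture]
Since $P(E_\phi)>4\pi$, Theorem \ref{main theorem} implies the Kepler conjecture. We do not reprove that result. We use the local inequality by which Hales and Ferguson established it (Theorem \ref{HF theorem}), and this is the only computer-assisted ingredient.
\end{remark}

\begin{remark}[The range of $\phi$]
The proof uses compactness and gives no numerical value for $\phi_1$. It says nothing about the dry problem $\phi=0$. The computations in \cite{LGL} indicate that close-packed structures cease to be optimal when $\phi$ is small.
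\end{remark}

\subsection{Idea of proof}
We replace the constraint on $\phi$ by a small price $\lambda$ per unit volume. Neighboring bubbles then press on one another with a force close to $f=\sqrt2\lambda$, and the argument proceeds at three levels of accuracy.

At order $f$ the problem is that of packing balls. We localize the Hales--Ferguson inequality to show that each defect in the arrangement of the centers costs at least a constant times $f$, however rare the defects are. Deforming a bubble gains only $O(f^2\log(1/f))$.

At order $f^2$ the close packings are distinguished by the interaction of the twelve contacts of a bubble through its surface. This is computed with the Green function of \cite{MW}. An fcc site costs $\frac{f^2}{4\pi}\log(11^5/54^3)$ more than an hcp site, and $11^5=161051$ exceeds $54^3=157464$.

Where all sites are hcp, no error can be afforded. There we use the exact contact pressures of the best hexagonal foam as multipliers for the constraint that bubbles do not overlap. What remains at each site is a function of the nearby distances between centers. Its linear terms cancel in the sum, because $Y$ has two classes of bonds and the family $Y_\ell$ has two free parameters. Its quadratic terms are absorbed by the stability of the sphere. The division into a cost for defects and a rigidity estimate away from them is modeled on the crystallization theorems of Theil \cite{The} and Flatley and Theil \cite{FT}.

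\subsection{Organization of the paper}
Section \ref{sec:prelim} collects preliminaries. In Section \ref{sec:kepler} we localize the Kepler inequality, and in Section \ref{sec:loads} we study one bubble under twelve loads. The hexagonal foam is constructed in Section \ref{sec:hex}. Section \ref{sec:lower} contains the main lower bound, from which Theorems \ref{main theorem}--\ref{expansion theorem} are deduced in Section \ref{sec:proofs}.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Notation}
We set $V_0=4\sqrt2$ and, for a set $E$ of finite volume,
\[
\D(E)=P(E)-4\pi+4\big||E|-\omega\big|\,.
\]
The isoperimetric inequality gives $\D(E)\geq||E|-\omega|$. Throughout, $\lambda>0$ is small, $f=\sqrt2\lambda$, and $L=\log(1/f)$. The letters $C,c$ denote positive absolute constants. The symbol $O(f^{a+})$ means $O(f^{a+\sigma})$ for some absolute $\sigma>0$; it absorbs powers of $L$. For periodic configurations, sums and cardinalities are taken over one period cell $T$. The Voronoi cell of a point $x$ of a discrete set is denoted by $\Vor(x)$.

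\subsection{The Hales--Ferguson inequality}
A \emph{packing} is a subset of $\R^3$ with mutual distances at least $2$. It is \emph{saturated} if no point can be added. A \emph{close packing} is a stack of triangular lattices of side $2$ in which each point is at distance $2$ from three points of each adjacent layer. Each point then has twelve neighbors. They form the \emph{hcp arrangement} if the two adjacent layers are mirror images, and the \emph{fcc arrangement} otherwise. Conversely, a nonempty packing in which every point is surrounded by one of these two arrangements is a close packing \cite[Section 1.3]{Hal12}.

\begin{theorem}[Hales--Ferguson \cite{Hal05,HF}]\label{HF theorem}
There is an absolute constant $r\geq10$ with the following property. To every saturated packing $X$ are associated sets $\VC(x)\subset B_r(x)$, $x\in X$, which tile $\R^3$ up to null sets; a family of tetrahedra $Q$ with vertices in $X$, each with five edges of length at most $2.51$ and the sixth of length at most $\sqrt8$; and uniformly bounded numbers $A_1(Q,x)$, one for each vertex $x$ of $Q$. They satisfy:
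\begin{enumerate}[label=(\roman*)]
\item $\sum_{x\in Q}A_1(Q,x)=0$. Moreover $|A_1(Q,x)|\leq Ct$ if the edge lengths of $Q$ are within $t$ of $(2,2,2,2,2,2)$ or of $(2,2,2,2,2,\sqrt8)$.
\item Almost every point of $\Vor(x)$ lies in $\VC(x)$, unless the segment joining it to $x$ crosses a triangle with vertices in $X$ having two sides at most $2.51$ and the third at most $\sqrt8$.
\item The number $a_x:=|\VC(x)|+\sum_{Q\ni x}A_1(Q,x)$ is at least $V_0$. For every $t>0$ there is $c(t)>0$ such that $a_x\geq V_0+c(t)$, unless the other points of $X$ within distance $2.51$ of $x$ are twelve in number and lie within $t$ of an fcc or hcp arrangement about $x$.
\end{enumerate}
\end{theorem}

We indicate how this statement is read from the source. The objects are the $V$-cells, the $Q$-system, and the correction terms of \cite[Sections 3--5]{Hal05}. Item (ii) is part of the definition of $V$-cells, and the identity in (i) is the one used to prove that the correction is negligible. The number $a_x$ is a decreasing affine function of the score, which is continuous on the compact space of decomposition stars. Thus (iii) follows from \cite[Theorems 1.6 and 1.7]{Hal05}, which identify the maximum of the score and the maximizers.

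The second assertion of (i) comes from the formulas. If $\delta_{\rm oct}$ is the density of the balls in a regular octahedron, then $4\delta_{\rm oct}A_1(Q,x)=\mathrm{vor}(Q,x)-\sigma(Q,x)$, where
\[
\mathrm{vor}(Q,x)=\tfrac43(\text{solid angle of $Q$ at $x$})-4\delta_{\rm oct}(\text{volume of the part of $Q$ closest to $x$})\,.
\]
The score $\sigma(Q,x)$ is one of finitely many expressions. These are the mean of $\mathrm{vor}$ over the four vertices, the analytic continuation of $\mathrm{vor}$, and the averages of these over the two ends of the long edge, possibly plus half the difference of a truncated version of $\mathrm{vor}$ at those ends. All of them are Lipschitz near the two shapes in (i). For the regular tetrahedron, $\mathrm{vor}$ is the same at all vertices. The second shape is a quarter of a regular octahedron; there $\mathrm{vor}$ vanishes at all vertices by the definition of $\delta_{\rm oct}$, and the truncated terms cancel by symmetry. So $A_1=0$ for both shapes.

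The construction is local, and when $X$ is periodic we make the choices in it periodically.

\subsection{Nearly close-packed sets}\label{subsec:close}
The segments joining neighbors in a close packing, called \emph{bonds}, are the edges of a tiling by regular tetrahedra and octahedra, called \emph{cells}. Each bond lies in two cells of each kind. Each point lies in eight tetrahedra and six octahedra, which form its \emph{star}. Fix a small $\eta>0$.

\begin{definition}[Regular and interior points]
Let $X\subset\R^3$ have mutual distances at least $1.9$. A point $x\in X$ is \emph{regular} if there is a close packing $X_0$ such that each point of $X\cap B_{10r}(x)$ is within $\eta$ of $X_0$, and each point of $X_0\cap B_{10r}(x)$ is within $\eta$ of $X$. Near such a point, $X$ inherits bonds, cells, stars, and the types fcc and hcp. We write $\ell_e$ for the length of a bond $e$, and set
\[
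s_x=\sum_{e\ni x}|\ell_e-2|\ \text{ if $x$ is regular}\,,\qquad s_x=1\ \text{ otherwise}\,,\qquad d_x=\sum_{y\in X\cap B_{3r}(x)}s_y\,.
\]
The point $x$ is \emph{interior} if all points of $X\cap B_{3r}(x)$ are regular. In that case $d_x\leq C\eta$.
\end{definition}

The regular tetrahedron and octahedron are infinitesimally rigid, so their edge lengths are local coordinates for their shapes. Hence a finite union of cells connected through faces is determined, smoothly and up to isometry, by its bond lengths. In particular, if $x$ is interior, then $X\cap B_{2r}(x)$ is within $Cd_x$ of a close packing.

At a regular cell $Z$, the derivative of the volume with respect to any edge length is $\alpha_Z=\sqrt2/6$ for a tetrahedron and $\alpha_Z=\sqrt2/3$ for an octahedron, by symmetry and scaling. We share the volume of a nearly regular cell among its $\#Z$ vertices by setting
\[
v(Z,x)=\frac1{\#Z}\Big(|Z|-\alpha_Z\sum_{e\subset Z}(\ell_e-2)\Big)+\frac{\alpha_Z}2\sum_{x\in e\subset Z}(\ell_e-2)\,.
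\]
Then $\sum_{x\in Z}v(Z,x)=|Z|$. For regular $x$, the number $v_x:=\sum_{Z\ni x}v(Z,x)$ is a smooth function of the bond lengths of the star, and
\begin{equation}\label{volume expansion}
v_x=V_0+\frac1{\sqrt2}\sum_{e\ni x}(\ell_e-2)+O(d_x^2)\,.
\end{equation}

The bonds of $Y_\ell$ are \emph{horizontal} or \emph{oblique}. The symmetry group acts transitively on the points and on each class of bonds. The group $\Gamma_0$ does not depend on $\ell$, fixes no nonzero vector, and is the full symmetry group of the star of $0$. The volume per point is
\[
V(\ell)=v_0=\tfrac{\sqrt3}{2}\,\ell'^2\big(\ell''^2-\ell'^2/3\big)^{1/2}\,.
\]
We number the bonds at $0$ by $k=1,\dots,12$ and write $\ell_k\in\{\ell',\ell''\}$ for their lengths. The ends of the $k$-th bond are exchanged by a symmetry $g_k$: the reflection in its bisecting plane if it is horizontal, and the reflection through its midpoint if it is oblique. We set $\iota_k=1$ in the first case and $\iota_k=-1$ in the second.

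We will also need frames at an interior point $x$. Fix a reference star of each type, centered at $0$ and with neighbors $2n_1,\dots,2n_{12}$; for hcp we take the star of $0\in Y$. Choose a matching of the star of $x$ with the reference star of its type, and let $O_x\in O(3)$ be the linear part of the isometry giving the best least squares fit. Let $e=xy$ be the $k$-th bond at $x$.
\begin{itemize}
\item If $x$ and $y$ are both hcp, the matching extends to one of their two stars with those of $0$ and $2n_k$ in $Y$. Let $O_e\in O(3)$ give the best fit for this matching subject to $O_en_k=(y-x)/\ell_e$, and set $R_k=O_x^{-1}O_e$.
\item Otherwise, let $R_k$ be the smallest rotation with $O_xR_kn_k=(y-x)/\ell_e$.
\end{itemize}
For small $\eta$ the best fits are unique and depend smoothly on the points. So $R^x:=(R_1,\dots,R_{12})$ satisfies
\begin{equation}\label{frames}
|R^x-I|\leq Cd_x\,.
\end{equation}

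The \emph{patch} of $x$ is the union of the stars of $x$ and its neighbors; it lies in $B_5(x)$. If these thirteen points are hcp, then $R^x$ is a smooth $\Gamma_0$-equivariant function of the bond lengths of the patch. The realizable lengths form a submanifold. Composing with the nearest point projection onto it, we extend this function equivariantly to all lengths close to $2$. Its value at $0\in Y_\ell$, where $O_0=I$, is denoted by $R(\ell)$.

\subsection{Almost minimal sets}
We call $E$ \emph{almost minimal} if $P(E)\leq P(F)+124|E\Delta F|$ for every set $F$. We use two standard facts. First, the density estimates \cite[Theorem 21.11]{Mag} and a covering argument give, for the usual representative of $E$,
\begin{equation}\label{neighborhood}
|\{y:\dist(y,\partial E)\leq2\}|\leq CP(E)\,.
\end{equation}
Second, if $E$ is almost minimal and $\D(E)\to0$, then $\partial E$ is a radial graph about the barycenter of $E$ which converges in $C^1$ to the unit sphere. This follows from the stability of the isoperimetric inequality \cite{FMP} and the regularity theory in \cite[Chapter 26]{Mag}, as in \cite{CL}.

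The next lemma is close to arguments in \cite{Car,MNR1}. It relies on the inequality
\begin{equation}\label{differences}
P(E\setminus F)+P(F\setminus E)\leq P(E)+P(F)\,.
\end{equation}

\begin{lemma}\label{almost minimal lemma}
Let $B$ be a ball and $\{S_j\}$ a finite disjoint family of sets of finite perimeter. Suppose that
\[
\sum_jP(S_j)\leq\sum_j\big(P(S_j')+4|S_j\Delta S_j'|\big)
\]
for every disjoint family with $S_j\Delta S_j'\subset B$. If $S_i\subset B$ or $S_i^c\subset B$, then $S_i$ is almost minimal.
\end{lemma}

\begin{proof}
We show that $P(S_i)\leq P(F)+8|S_i\Delta F|$. Intersecting a set of finite volume with a ball does not increase its perimeter, so we may assume $S_i\Delta F\subset B$. Since $P(F\cap S_i)+P(F\cup S_i)\leq P(F)+P(S_i)$, it suffices to treat subsets and supersets of $S_i$. Subsets are competitors.

Let $F$ minimize $P(F)+8|F\setminus S_i|$ among sets with $S_i\subset F\subset S_i\cup B$. For $j\neq i$ we have $P(F)\leq P(F\setminus S_j)$, so $P(S_j\setminus F)\leq P(S_j)$ by \eqref{differences}. Testing the hypothesis with $F$ and the sets $S_j\setminus F$ gives $P(S_i)\leq P(F)+8|F\setminus S_i|$.
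\end{proof}

\subsection{Nearly spherical sets}
We use coordinates in which the constraint between two bubbles is linear. Let $n_1,\dots,n_{12}$ belong to one of the reference stars. Fix a smooth vector field $\xi$ on $\mathbb S^2$, equivariant under the symmetries of the star, such that $\xi(x)\cdot x=1$ everywhere and $\xi(x)=n_k/(n_k\cdot x)$ when $|x-n_k|\leq0.2$. Fix a smooth function $\zeta$ equal to $1$ on $[0,0.3]$ and to $0$ on $[0.4,\infty)$. For $R\in SO(3)^{12}$ close to $I$, the map
\[
\Psi_R(y)=\exp\Big(\sum_k\zeta\big(\big|\tfrac y{|y|}-n_k\big|\big)\log R_k\Big)y
\]
preserves spheres about $0$ and equals $R_k$ near the direction $n_k$. For $u$ small in $C^1(\mathbb S^2)$, let $E(u,R)$ be the set bounded by $\{\Psi_R(x+u(x)\xi(x)):x\in\mathbb S^2\}$. Every set whose boundary is $C^1$-close to $\mathbb S^2$ has this form, for any given $R$ close to $I$.

Let $D_k=\{z\perp n_k:|z|\leq0.1\}$. For $z\in D_k$, the ray $t\mapsto R_k(z+tn_k)$, $t\geq0$, leaves $E(u,R)$ at the height
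\[
h_k^u(z)=\sqrt{1-|z|^2}+\frac{u\big(z+\sqrt{1-|z|^2}\,n_k\big)}{\sqrt{1-|z|^2}}\,,
\]
which is affine in $u$ and independent of $R$. For $E=E(u,R)$ and $p\in\R$, we set
\[
W_p(u,R)=P(E)-4\pi-(2+p)(|E|-\omega)+(|E|-\omega)^2+\Big|\int_Ey\,dy\Big|^2\,.
\]
If $|p|\leq1$ and $E$ has barycenter $0$, then
\begin{equation}\label{D versus W}
\D(E)\geq W_p(u,R)\,,\quad\text{with equality when }|E|=\omega\,.
\end{equation}
We write $\|\cdot\|$ for the norm of $H^1(\mathbb S^2)$ and of its dual, and use primes for derivatives in $u$. Let $q$ be the symmetric bilinear form with
\[
q(u,u)=\int_{\mathbb S^2}\big(|\nabla u|^2-2u^2\big)+2\Big(\int_{\mathbb S^2}u\Big)^2+2\Big|\int_{\mathbb S^2}u\,x\Big|^2\,.
\]
Expansion in spherical harmonics gives $q(u,u)\geq c\|u\|^2$, as in \cite{Fug}.

\begin{lemma}\label{taylor lemma}
There is $\eps_0>0$ such that if $\|u\|_{C^1}$, $\|\bar u\|_{C^1}$, $|R-I|$, $|\bar R-I|$ and $|p|$ are at most $\eps_0$, then, with $\Theta=\|\bar u\|+|p|$:
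\begin{enumerate}[label=(\roman*)]
\item $W_p(u,R)\geq W_p(\bar u,R)+W_p'(\bar u,\bar R)[u-\bar u]+c\|u-\bar u\|^2-C\Theta^2|R-\bar R|^2$;
\item the first and second derivatives of $R\mapsto W_p(\bar u,R)$ are bounded by $C\Theta^2$;
\item $\|W_p'(u,R)-W_p'(\bar u,\bar R)\|\leq C\|u-\bar u\|+C\Theta|R-\bar R|$;
\item $W_p(\bar u,I)=\frac12q(\bar u,\bar u)-p\int\bar u+O(\|\bar u\|_{C^1}\Theta^2)$, and
\[
W_p'(\bar u,I)[\varphi]=q(\bar u,\varphi)-p\textstyle\int\varphi+O(\|\bar u\|_{C^1}\Theta\|\varphi\|)\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The area, volume and first moment of $E(u,R)$ are integrals over $\mathbb S^2$ of smooth functions of $(x,u,\nabla u,R)$. So $W_p''(u,R)$ is a bounded bilinear form on $H^1$. In the operator norm it is Lipschitz in $(u,p)\in C^1\times\R$ and smooth in $R$, with uniform bounds.

For every $R$, the set $E(0,R)$ is the unit ball, which is critical for $W_0$. Hence $W_p(0,R)=0$, and $W_p'(0,R)$ is $-p$ times a functional that is smooth in $R$ and equals $\varphi\mapsto\int\varphi$ at $R=I$. The second variation at a critical point depends only on the normal velocity, so $W_0''(0,I)=q$. Therefore $W_p''$ is uniformly coercive for small $\eps_0$.

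Taylor's formula in $u$ about $0$ now gives (ii), (iv), and $\|\partial_RW_p'(\bar u,R)\|\leq C\Theta$. This bound and Taylor's formula about $\bar u$ give (iii) and, with Young's inequality, (i).
\end{proof}

\section{Localization of the Kepler Inequality}\label{sec:kepler}

The centers of deformed bubbles may be slightly closer than $2$, so Theorem \ref{HF theorem} applies to them only with a small error at every point. We now confine this error to a neighborhood of the defects. For $U\subset X$, let $\partial U$ be the set of points of $U$ within distance $4r$ of $X\setminus U$.

\begin{theorem}[Cost of Defects]\label{defect theorem}
For every sufficiently small $\eta$ and every $M>0$ there exist $\eps,\theta>0$ with the following property. Every nonempty periodic set $X$ with mutual distances at least $2-\eps$ contains a periodic set $U$ of interior points such that
\begin{equation}\label{defect inequality}
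|T|-V_0\,\#X\geq\sum_{x\in U}(v_x-V_0)+M\sum_{x\in\partial U}d_x+\theta\,\#(X\setminus U)\,.
\end{equation}
\end{theorem}

\begin{proof}
Enlarge $X$ to a maximal periodic set $X'$ with mutual distances at least $2-\eps$. No point is added within $9r$ of a regular point. Let $\mathcal B$ consist of the added points and the points of $X$ that are not regular, and let $n=\#\mathcal B$. If $n=0$, then $\sum v_x=|T|$ and we take $U=X$. So assume $n>0$.

We set $s_x=1$ at added points and define $d_x$ on $X'$ as before. We apply Theorem \ref{HF theorem} to $\frac2{2-\eps}X'$ and scale back, obtaining numbers $a_x\geq V_0-C\eps$ for $x\in X'$. Sums below run over $X'$ unless otherwise indicated.

\medskip
\noindent\textit{Step one}: We compare $a_x$ with $v_x$. For every $x\in X'$, set
\[
v_x=|\Vor(x)|+\sum_Z\big(v(Z,x)-|\Vor(x)\cap Z|\big)\,,
\]
where $Z$ runs over the cells that contain $x$ and have a regular vertex. This agrees with the earlier definition at regular points, whose Voronoi cells lie in their stars. Each such $Z$ is covered by the Voronoi cells of its vertices, so $\sum v_x=|T|$. Also $|v_x|\leq C$. We claim that
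\begin{equation}\label{flux}
a_x-v_x=\sum_{|y-x|<2r}t(x,y)\,,\qquad t(x,y)=-t(y,x)\,,\qquad|t(x,y)|\leq C(d_x+\eps)\,.
\end{equation}

Indeed, $|\VC(x)|-|\Vor(x)|$ is the sum over $y$ of $|\VC(x)\cap\Vor(y)|-|\Vor(x)\cap\VC(y)|$. The remaining terms of $a_x-v_x$ are $A_1(Q,x)$ and $|\Vor(x)\cap Z|-v(Z,x)$. Each is a function $g$ with zero sum on a set of $m$ vertices, and so $g(x)=\sum_y(g(x)-g(y))/m$. This defines a bounded antisymmetric $t$, and proves \eqref{flux} if $x$ is not interior, since then $d_x\geq1$.

If $x$ is interior, then $X'\cap B_{2r}(x)$ is within $Cd_x$ of a close packing. The terms coming from cells are $O(d_x)$, because they vanish for regular cells. Every $Q$ containing $x$ is close to a regular tetrahedron or a quarter of an octahedron, so its terms are $O(d_x+\eps)$ by Theorem \ref{HF theorem}(i). In a close packing, the triangles of Theorem \ref{HF theorem}(ii) are the faces of cells and the halves of equatorial squares of octahedra. Those without $y$ as a vertex miss the interior of $\Vor(y)$, while a triangle with vertex $y$ hides only a null set from $y$. Hence $|\Vor(y)\setminus\VC(y)|\leq Cd_x$ whenever $|y-x|\leq r+2$. This completes the proof of \eqref{flux}.

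\medskip
\noindent\textit{Step two}: There are $r_\eta,c_\eta>0$ such that, for small $\eps$, every point of $\mathcal B$ is within $r_\eta$ of an added point or of a point $y$ with $a_y\geq V_0+c_\eta$. Otherwise we could take a sequence of counterexamples with $r_\eta\to\infty$ and $c_\eta,\eps\to0$, centered at points that are not regular. By Theorem \ref{HF theorem}(iii), a subsequence would converge locally to a packing in which every point has an fcc or hcp arrangement. The limit is a close packing, so the centers would eventually be regular, a contradiction.

\medskip
\noindent\textit{Step three}: For a large $K\geq10r+r_\eta$, define
\[
\psi(x)=\big(1+e^{K-\dist(x,\mathcal B)/K}\big)^{-1}\,,\qquad\chi=\psi(1-\psi)\,.
\]
If $|x-y|\leq10r$, then
\begin{equation}\label{weights}
\chi(y)\leq C\chi(x)\,,\qquad|\psi(x)-\psi(y)|\leq C\chi(x)/K\,.
\end{equation}
Moreover $\psi\leq Ce^{-K}$ within $10r$ of $\mathcal B$, $\psi\leq1/2$ within $r_\eta$ of $\mathcal B$, and $\sum(1-\psi)\leq C_Kn$, where $C_K$ depends only on $K$. Since $\psi^2+\chi+(1-\psi)=1$,
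\begin{align*}
|T|-V_0\#X={}&\sum\psi^2(v_x-V_0)+\sum\chi(v_x-V_0)\\
&+\Big[\sum(1-\psi)(a_x-V_0)+V_0\#(X'\setminus X)\Big]-\sum(1-\psi)(a_x-v_x)\,.
\end{align*}
We estimate the four terms in turn.

Let $U_\tau$ be the set of interior points with $\psi^2>\tau$. At most $Cn$ points are not interior, and $\psi\leq Ce^{-K}$ at each of them. So the first term is at least $\int_0^1\sum_{U_\tau}(v_x-V_0)\,d\tau-Ce^{-K}n$.

At interior points, \eqref{volume expansion} and $\ell_e\geq2-\eps$ give $v_x-V_0\geq s_x/\sqrt2-C\eps-C\eta d_x$. By \eqref{weights}, $\sum\chi d_x\leq C\sum\chi s_x$. For small $\eta$, the second term is therefore at least $c\sum\chi d_x-(C_K\eps+Ce^{-K})n$.

By step two, the bracket is at least $(c_\eta'-C_K\eps)n$, where $c_\eta'>0$ depends only on $\eta$. Finally, by \eqref{flux} and \eqref{weights},
\[
\Big|\sum(1-\psi)(a_x-v_x)\Big|=\frac12\Big|\sum_{x,y}(\psi(y)-\psi(x))\,t(x,y)\Big|\leq\frac CK\sum\chi d_x+C_K\eps n\,.
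\]
Altogether,
\begin{equation}\label{averaged}
|T|-V_0\#X\geq\int_0^1\sum_{U_\tau}(v_x-V_0)\,d\tau+\Big(c-\frac CK\Big)\sum\chi d_x+\big(c_\eta'-Ce^{-K}-C_K\eps\big)n\,.
\end{equation}

\medskip
\noindent\textit{Step four}: If $x\in\partial U_\tau$, then either $x$ is within $7r$ of $\mathcal B$ and $\tau\leq Ce^{-K}$, or $\psi(y)^2\leq\tau<\psi(x)^2$ for some $y$ with $|y-x|\leq4r$. Hence, by \eqref{weights},
\[
\int_0^1\Big(M\sum_{\partial U_\tau}d_x+\theta\,\#(X\setminus U_\tau)\Big)d\tau\leq\frac{CM}K\sum\chi d_x+\big(CMe^{-K}+C_K\theta\big)n\,.
\]
Choose $K$ large and then $\eps,\theta$ small, so that the right side is at most the sum of the last two terms in \eqref{averaged}. Then \eqref{defect inequality} holds for $U_\tau$ on average over $\tau$, and so for some $\tau$.
\end{proof}

\section{A Bubble under Twelve Loads}\label{sec:loads}

In this section $n_1,\dots,n_{12}$ may be of either type. Let $2\pi\varrho^2=f$. On each $D_k$, let $\nu$ be twice the Lebesgue measure on $\{|z|\leq\varrho\}$, so that $\nu$ has mass $f$. Let $A_k\subset\mathbb S^2$ be the cap about $n_k$ lying over this disk, and let $A=\bigcup_kA_k$. Then
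\begin{equation}\label{trace}
\int(h_k^u-h_k^{\bar u})\,d\nu=2\int_{A_k}(u-\bar u)=O\big(f\sqrt L\,\|u-\bar u\|\big)\,,
\end{equation}
by H\"older's inequality and the bound $C\sqrt m$ for the embedding of $H^1(\mathbb S^2)$ in the Lebesgue space of exponent $m=\log(1/f)$. With $p_0=\mathcal H^2(A)/2\pi=O(f)$, we define
\[
\LL(u,R)=W_{p_0}(u,R)+\sum_k\int(h_k^u-1)\,d\nu\,.
\]
We also set
\[
\Sigma_k=\sum_{j\neq k}(n_j\cdot n_k)\log\frac2{1-n_j\cdot n_k}\,,\qquad b_k=\frac f{4\pi}\Big(\log\frac{8\pi}f-5+\Sigma_k\Big)\,.
\]

For every fcc direction and every horizontal hcp direction, the products $n_j\cdot n_k$ are $\frac12,0,-\frac12,-1$, with multiplicities $4,2,4,1$. This gives $\Sigma_k=\log9$. For an oblique hcp direction they are $\frac12,0,-\frac12,-\frac13,-\frac56$, with multiplicities $4,2,2,1,2$. This gives $\Sigma_k=\log9+\frac13\log(11^5/54^3)$. Consequently
\begin{equation}\label{sum of b}
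\sum_kb_k=\frac{3f}\pi\Big(\log\frac\kappa f-\frac12\Big)\,,
\end{equation}
where $\kappa$ is $\kappa_{\hcp}$ or $\kappa_{\fcc}:=72\pi e^{-9/2}$, according to the type. Note that $\kappa_{\fcc}<\kappa_{\hcp}$.

\begin{lemma}[Response to the Loads]\label{load lemma}
There is $w\in C^1(\mathbb S^2)$, invariant under the symmetries of the star, with $\int w=0$, $\|w\|\leq Cf\sqrt L$ and $\|w\|_{C^1}\leq C\sqrt f$, such that:
\begin{enumerate}[label=(\roman*)]
\item $h_k^w\leq1-b_k+Cf^{5/4}$ on $D_k$, and $h_k^w=1-b_k+O(f^{5/4})$ on $\{|z|\leq\varrho\}$;
\item $\LL(w,I)=-\frac{3f^2}{2\pi}\log(\kappa/f)+O(f^{2+})$;
\item if $\|u\|_{C^1}\leq\eps_0$ and $|R-I|\leq\eps_0$, then
\[
\LL(u,R)\geq\LL(w,I)+c\|u-w\|^2-Cf|R-I|^2-O(f^{2+})\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Following \cite{MW}, let
\[
\mathcal G(t)=\frac1{4\pi}\Big(t\log\frac2{1-t}-\frac12-\frac43t\Big)\,,\qquad w(x)=-2\int_A\mathcal G(x\cdot y)\,d\mathcal H^2(y)\,.
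\]
A direct computation shows that $x\mapsto\mathcal G(x\cdot y)$ is orthogonal to constants and linear functions, and that $(-\Delta-2)\mathcal G(x\cdot y)$ is the Dirac mass at $y$ minus $(1+3x\cdot y)/4\pi$. Since $\sum n_k=0$, it follows that
\begin{equation}\label{linear equation}
q(w,\varphi)+2\int_A\varphi=p_0\int\varphi\qquad\text{for all }\varphi\in H^1(\mathbb S^2)\,.
\end{equation}
Taking $\varphi=w$ and using \eqref{trace} gives $\|w\|\leq Cf\sqrt L$. The kernel gives $|w|\leq CfL$ and $|\nabla w|\leq C\varrho$.

For $|z|\geq f^{1/4}$ we have $h_k^w\leq1-\frac12f^{1/2}+CfL$, which is stronger than (i). For $|z|\leq f^{1/4}$, we freeze the kernel on the caps $A_j$ with $j\neq k$ and expand it on $A_k$. This yields
\[
h_k^w(z)=\sqrt{1-|z|^2}+\frac f{4\pi}\Big(6-\Sigma_k-\log4+\frac1{\pi\varrho^2}\int_{|z'|\leq\varrho}\log|z-z'|^2\,dz'\Big)+O(f^{5/4})\,.
\]
The mean value in this formula equals $\log\varrho^2-1+|z|^2/\varrho^2$ for $|z|\leq\varrho$. For $|z|>\varrho$ it equals $\log|z|^2$, which is smaller than that expression. Since $f/4\pi\varrho^2=1/2$, we obtain (i).

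By (i), $\sum_k\int(h_k^w-1)\,d\nu=-f\sum b_k+O(f^{2+})$, while $\sum_k\int(h_k^0-1)\,d\nu=-3f^2/2\pi+O(f^3)$. So \eqref{trace} and \eqref{linear equation} give
\[
q(w,w)=f\sum_kb_k-\frac{3f^2}{2\pi}+O(f^{2+})\,.
\]
Now (ii) follows from Lemma \ref{taylor lemma}(iv) and \eqref{sum of b}. The same lemma and \eqref{linear equation} give
\begin{equation}\label{almost critical}
\|\LL'(w,I)\|=O(f^{1+})\,.
\end{equation}
Then (iii) follows from Lemma \ref{taylor lemma}(i)--(ii) with $(\bar u,\bar R)=(w,I)$, using $f^2L|R-I|\leq f|R-I|^2+f^3L^2$.
\end{proof}

\section{Existence and Structure of the Hexagonal Foam}\label{sec:hex}

In this section $w$, $b_k$ and $\LL$ refer to the hcp type. We write $|\mu|$ for the mass of a measure $\mu$.

\begin{theorem}[The Hexagonal Foam]\label{hex theorem}
For small $\lambda$ there is a hexagonal foam $\E^\lambda$, with lengths $\ell^*$ and an almost minimal bubble $E_*=E(u_*,R(\ell^*))$, which has the following properties.
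\begin{enumerate}[label=(\roman*)]
\item We have $\|u_*\|_{C^1}\to0$ as $\lambda\to0$, $\|u_*-w\|=O(f^{1+})$, $\ell_k^*=2-2b_k+O(f^{1+})$, and
\[
e_\lambda:=\D(E_*)+\lambda V(\ell^*)=\lambda V_0-\frac{3f^2}{2\pi}\log\frac{\kappa_{\hcp}}f+O(f^{2+})\,.
\]
\item There are $p_*=O(f)$ and measures $\mu_k\geq0$ on $D_k$, permuted by $\Gamma_0$ and invariant under $z\mapsto\iota_kz$, such that $\int(h_k^{u_*}-\ell_k^*/2)\,d\mu_k=0$ and $(u_*,\ell^*)$ is a critical point in $C^1(\mathbb S^2)\times\R^2$ of
\begin{equation}\label{lagrangian}
W_{p_*}(u,R(\ell))+\lambda V(\ell)+\sum_k\int\big(h_k^u-\ell_k/2\big)\,d\mu_k\,.
\end{equation}
\item We have $|\mu_k|=f+O(f^2L)$ and, for all $u,\bar u$,
\[
\int(h_k^u-h_k^{\bar u})\,d(\mu_k-\nu)=O(f^{1+})\|u-\bar u\|\,,\qquad\int(h_k^w-1)\,d(\mu_k-\nu)=O(f^{2+})\,.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\textit{Step one}: By the direct method, there is a minimizer $(E_*,\ell^*)$ of
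\begin{equation}\label{symmetric problem}
\D(E)+\lambda V(\ell)+5\sum_{k=1}^{12}|E\cap g_kE|
\end{equation}
among $\ell\in[1.99,2.01]^2$ and $\Gamma_0$-invariant sets $E\subset B_{1.1}$. We show that every minimizer has the stated properties.

Since $g_k$ is an involution, \eqref{differences} gives $P(E\setminus g_kE)\leq P(E)$. The twelve lenses $B_{1.1}\cap g_kB_{1.1}$ have disjoint closures. So removing all the overlaps from $E$ does not increase its perimeter, and increases $\D$ by at most $4\sum_k|E\cap g_kE|$. Hence $E_*$ has no overlaps, and its images at the points of $Y_{\ell^*}$ are disjoint.

The set $E_*$ minimizes $F\mapsto P(F)+124|E_*\Delta F|$ among invariant subsets of $B_{1.1}$. Among all sets, this functional has a minimizer contained in $B_{1.1}$. The functional is submodular, so the intersection of the $\Gamma_0$-images of that minimizer is an invariant minimizer. Thus $E_*$ is almost minimal.

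Comparison with the unit ball and $\ell=(2,2)$ gives $\D(E_*)+\lambda V(\ell^*)\leq\lambda V_0$. By symmetry, the barycenter of $E_*$ is $0$. So $\partial E_*\to\mathbb S^2$ in $C^1$ as $\lambda\to0$, and disjointness gives $\ell_k^*\geq2-o(1)$. Since $V(\ell^*)\leq V_0$ and $V$ is strictly increasing in both lengths, $\ell^*\to(2,2)$.

Finally, $|E_*|=\omega$. Otherwise a dilation of $E_*$ and $\ell^*$ would change \eqref{symmetric problem} at the nonzero rate $8\pi\pm16\pi+o(1)$.

\medskip
\noindent\textit{Step two}: We prove (i). For invariant $u$ small in $C^1$ and $\ell$ close to $(2,2)$, the set $E=E(u,R(\ell))$ is the bubble of a hexagonal foam on $Y_\ell$ exactly when
\begin{equation}\label{constraints}
|E|=\omega\,,\qquad h_k^u(z)+h_k^u(\iota_kz)\leq\ell_k\quad\text{for all $k$ and }z\in D_k\,.
\end{equation}
In that case $\gamma_k:=\int(\ell_k/2-h_k^u)\,d\nu\geq0$. Write $m=\max_k|\ell_k-2|$. By \eqref{volume expansion}, \eqref{D versus W}, \eqref{trace} and Lemma \ref{load lemma}(i),
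\begin{align}
\D(E)+\lambda V(\ell)&=\lambda V_0+\LL(u,R(\ell))+\sum_k\gamma_k+O(fm^2)\,,\label{symmetric identity}\\
\tfrac f2(\ell_k-2)&=\gamma_k-fb_k+O\big(f^{9/4}+f\sqrt L\,\|u-w\|\big)\,.\label{symmetric lengths}
\end{align}

For the upper bound, take $\ell_k=2-2b_k+C_0f^{5/4}$ with $C_0$ large. Since $\int w=0$ and $|R(\ell)-I|\leq CfL$, we have $|E(w,R(\ell))|=\omega+O(f^2L^2)$. We restore the volume by adding to $w$ a constant of size $O(f^2L^2)$. Then \eqref{constraints} holds by Lemma \ref{load lemma}(i), and $\gamma_k=O(f^{9/4})$. By \eqref{symmetric identity} and Lemma \ref{taylor lemma},
\[
e_\lambda\leq\lambda V_0+\LL(w,I)+O(f^{2+})\,.
\]

Now apply \eqref{symmetric identity} and Lemma \ref{load lemma}(iii) to $(u_*,\ell^*)$. We obtain
\[
e_\lambda\geq\lambda V_0+\LL(w,I)+c\|u_*-w\|^2+\sum_k\gamma_k-Cfm^2-O(f^{2+})\,.
\]
By \eqref{symmetric lengths} and Young's inequality, $fm^2\leq Cm\sum\gamma_k+CfL\|u_*-w\|^2+Cf^3L^2$. Since $m\to0$, the term $Cfm^2$ can be absorbed. Comparing the two bounds gives the expansion of $e_\lambda$ and
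\begin{equation}\label{small gaps}
\|u_*-w\|^2+\sum_k\gamma_k=O(f^{2+})\,.
\end{equation}
The formula for $\ell_k^*$ then follows from \eqref{symmetric lengths}.

\medskip
\noindent\textit{Step three}: The pair $(u_*,\ell^*)$ is a local minimizer of $W_0(u,R(\ell))+\lambda V(\ell)$ among invariant $u$, subject to \eqref{constraints}. We regard the inequalities as affine constraints with values in spaces of continuous functions. They all become strict when both lengths increase. The volume can be adjusted freely by variations of $u$ supported away from the caps over the disks $D_k$, and these do not affect the heights. So the constraints are regular, and the multiplier rule \cite{ZK} applies.

It gives $p_*\in\R$ and measures $\mu_k\geq0$, carried by the sets where equality holds in \eqref{constraints}. Averaging, we may assume that they have the symmetries in (ii). Then $\int(h_k^{u_*}-\ell_k^*/2)\,d\mu_k=0$, and \eqref{lagrangian} is stationary under invariant variations. Its differential is $\Gamma_0$-invariant, so it vanishes on all variations.

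\medskip
\noindent\textit{Step four}: By \eqref{almost critical}, (i), and Lemma \ref{taylor lemma}(iii), $\|\LL'(u_*,R(\ell^*))\|=O(f^{1+})$. Let $\mathcal V$ be the derivative of $u\mapsto|E(u,R(\ell^*))|$ at $u_*$. Subtracting the stationarity condition in $u$, we find
\[
\sum_k\int(h_k^\varphi-h_k^0)\,d(\mu_k-\nu)-(p_*-p_0)\mathcal V[\varphi]=O(f^{1+})\|\varphi\|\,.
\]
A fixed nonzero $\varphi\geq0$ supported away from the caps gives $p_*-p_0=O(f^{1+})$, which completes (ii). Multiplying a general $\varphi$ by a fixed cutoff about $n_k$ gives the first integral estimate in (iii).

Stationarity in $\ell$, together with \eqref{volume expansion}, Lemma \ref{taylor lemma}(ii) and $|\ell_k^*-2|\leq CfL$, gives $3|\mu_k|=3f+O(f^2L)$. Finally, by (ii) and \eqref{small gaps},
\[
\int(h_k^{u_*}-1)\,d(\mu_k-\nu)=(\ell_k^*/2-1)(|\mu_k|-f)+\gamma_k=O(f^{2+})\,.
\]
By the first integral estimate, replacing $u_*$ with $w$ changes the left side by $O(f^{2+})$.
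\end{proof}

\section{The Lower Bound for Periodic Families}\label{sec:lower}

\begin{theorem}[Lower Bound]\label{lower bound theorem}
Let $\lambda$ be sufficiently small. If $\{E_i\}$ is a periodic family of disjoint almost minimal sets of finite volume, with $N\geq1$ sets per period, then
\[
\sum_{i=1}^N\D(E_i)+\lambda|T|\geq Ne_\lambda\,.
\]
Equality holds only if the family is congruent to $\E^\lambda$.
\end{theorem}

\begin{proof}
The parameters are chosen in the following order. First $\eta$ is small and $M$ is large, in terms of the absolute constants below. Theorem \ref{defect theorem} then provides $\eps$ and $\theta$. Next comes a threshold $\eps'$, and $\lambda$ is chosen last.

\medskip
\noindent\textit{Step one}: Call $E_i$ \emph{round} if $\D(E_i)\leq\eps'$. Let $X$ be the set of barycenters of round sets, and let $E_x$ be the set with barycenter $x$. For small $\eps'$, the round sets are so close to unit balls in $C^1$ that the distances in $X$ are at least $2-\eps$. Moreover, for interior $x$,
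\[
E_x=x+O_xE(u_x,R^x)\,,\qquad\|u_x\|_{C^1}\leq\eps_0\,.
\]
We take $\lambda V_0\leq\eps'/2$ and recall that $e_\lambda\leq\lambda V_0$. If $X$ is empty, the inequality is then strict. Otherwise let $U$ be given by Theorem \ref{defect theorem}, and put $N_b=\#(X\setminus U)$. By \eqref{defect inequality},
\begin{equation}\label{reduction}
\sum_i\D(E_i)+\lambda|T|-Ne_\lambda\geq\sum_{x\in U}\big(\D(E_x)+\lambda v_x-e_\lambda\big)+\lambda M\sum_{x\in\partial U}d_x+\lambda\theta N_b+\frac{\eps'}2(N-\#X)\,.
\end{equation}

Let $N_f$ be the number of fcc points in $U$. Call $x$ \emph{deep} if $x\in U\setminus\partial U$ and all points of $X\cap B_r(x)$ are hcp. At most $C(N_f+N_b)$ points of $U$ are not deep. Set $\rho_x=\|u_x-u_*\|$ if $x$ is deep. For the other points of $U$, set $\rho_x=\|u_x-w\|$, with $w$ of the same type as $x$.

\medskip
\noindent\textit{Step two}: We attach a measure to each bond. Let $e=xy$ be the $k$-th bond at $x\in U$, and let $n=(y-x)/\ell_e$. If $x$ and $y$ are both hcp, let $\mu_e$ be the image of $\mu_k$ under $O_e$, and let $m_e=\ell_e-\ell_k^*$. Otherwise let $\mu_e$ be the copy of $\nu$ on $n^\perp$, and let $m_e=\ell_e-2$.

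These definitions depend neither on the matching nor on the end of $e$ that is used. Indeed, in the first case two choices differ by a symmetry of $Y$ that carries the $k$-th bond at $0$ to some $j$-th bond at $0$. It lies in $\Gamma_0\cup\Gamma_0g_k$, so its linear part carries $\mu_k$ to $\mu_j$.

For $z\perp n$ with $|z|\leq0.1$, let $h_{xy}(z)$ be the value of $t$ at which the ray $x+z+tn$ leaves $E_x$. Thus $h_{xy}(O_xR_kz)=h_k^{u_x}(z)$ for $z\in D_k$. Since $E_x$ and $E_y$ are disjoint, $h_{xy}+h_{yx}\leq\ell_e$. We define
\[
\tau_{xy}=\int\big(h_{xy}-\ell_e/2\big)\,d\mu_e\,,\qquad J_x=\D(E_x)+\lambda v_x+\sum_y\tau_{xy}\,,
\]
where $y$ runs over the neighbors of $x$. For bonds with both ends in $U$, written $e\subset U$, we have $\gamma_e:=-\tau_{xy}-\tau_{yx}\geq0$. Then
\begin{equation}\label{splitting}
\sum_{x\in U}\big(\D(E_x)+\lambda v_x\big)=\sum_{x\in U}J_x+\sum_{e\subset U}\gamma_e-\sum_{x\in U,\ y\notin U}\tau_{xy}\,.
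\end{equation}

\medskip
\noindent\textit{Step three}: Suppose that $x\in U$ is not deep. By \eqref{volume expansion} and Theorem \ref{hex theorem}(iii),
\[
\lambda v_x-\frac12\sum_{e\ni x}|\mu_e|(\ell_e-2)\geq\lambda V_0-Cfd_x^2-O(f^{2+})\,.
\]
By Theorem \ref{hex theorem}(iii) again, replacing $\mu_k$ with $\nu$ in $\int(h_k^{u_x}-1)\,d\mu_k$ causes an error $O(f^{2+})+O(f^{1+})\rho_x$. We apply \eqref{D versus W}, Lemma \ref{load lemma} and \eqref{frames}, and compare with Theorem \ref{hex theorem}(i). Since $\kappa_{\fcc}<\kappa_{\hcp}$, this gives
\begin{equation}\label{general site}
J_x\geq e_\lambda+cf^2\,\mathbf 1_{\{x\text{ is fcc}\}}+c\rho_x^2-Cfd_x^2-O(f^{2+})\,.
\end{equation}

\medskip
\noindent\textit{Step four}: Suppose that $x$ is deep, with bonds $e_1,\dots,e_{12}$. Consider
\[
F=W_{p_*}(u_*,R^x)+\lambda v_x+\sum_k\int\big(h_k^{u_*}-\ell_{e_k}/2\big)\,d\mu_k\,.
\]
By Section \ref{subsec:close}, $F$ is a smooth $\Gamma_0$-invariant function of the bond lengths of the patch, and it is the same function for every deep point. We use \eqref{D versus W}, Lemma \ref{taylor lemma}(i) at $(u_*,R(\ell^*))$, and the stationarity of \eqref{lagrangian} in $u$. They give
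\[
J_x\geq F+c\rho_x^2-Cf^2L|R^x-R(\ell^*)|^2\,.
\]

At the lengths of $Y_{\ell^*}$ we have $F=e_\lambda$. Let $\beta_e^x$ be the partial derivatives of $F$ there. By Lemma \ref{taylor lemma}(ii), \eqref{volume expansion} and Theorem \ref{hex theorem}, they are $O(f^2L)$, and the second derivatives of $F$ are $O(f)$. Summing over the bonds of the patch, we thus have
\begin{equation}\label{deep site}
J_x\geq e_\lambda+c\rho_x^2+\sum_e\beta_e^xm_e-Cf\sum_em_e^2\,.
\end{equation}

On the family $Y_\ell$, the function $F$ coincides with \eqref{lagrangian} at $u=u_*$. So stationarity in $\ell$ says that the $\beta_e^x$ sum to zero over the horizontal bonds of the patch, and also over the oblique ones. Place these coefficients at every point of $Y$, which is unambiguous by $\Gamma_0$-invariance. The total coefficient $\sum_x\beta_e^x$ of a bond depends only on its class, by transitivity. Its sum over the bonds of that class in a period is zero. Hence every total coefficient vanishes.

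Returning to $X$, we conclude that the total coefficient of $m_e$ vanishes whenever all points whose patches contain $e$ are deep. At most $C(N_f+N_b)$ other bonds occur in \eqref{deep site}. For each of them, $f^2L|m_e|\leq fm_e^2+f^3L^2$.

We now sum \eqref{general site} and \eqref{deep site}. For $x\in\partial U$ we use $d_x^2\leq d_x$. For the other points, all bonds involved have both ends in $U$, and in \eqref{general site} we use $|\ell_e-2|\leq|m_e|+CfL$. The result is
\begin{equation}\label{sum of sites}
\sum_{x\in U}(J_x-e_\lambda)\geq cf^2N_f+c\sum_{x\in U}\rho_x^2-Cf\sum_{e\subset U}m_e^2-Cf\sum_{x\in\partial U}d_x-O(f^{2+})(N_f+N_b)\,.
\end{equation}

\medskip
\noindent\textit{Step five}: It remains to control $m_e$. For $x\in U$ and $e=xy$, we claim that
\begin{equation}\label{transfer bound}
\big|\tau_{xy}+\tfrac12|\mu_e|m_e\big|\leq Cf\sqrt L\,\rho_x+Cf^2L\,\mathbf 1_{\{x\text{ is not deep}\}}\,.
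\end{equation}
If $x$ is deep, the quantity on the left is $|\int(h_k^{u_x}-h_k^{u_*})\,d\mu_k|$ by Theorem \ref{hex theorem}(ii), and we use \eqref{trace} and Theorem \ref{hex theorem}(iii). If $x$ is not deep, we compare $u_x$ with $w$ in the same way, and use Lemma \ref{load lemma}(i) and $|\ell_k^*-2|\leq CfL$.

For $e\subset U$, we add \eqref{transfer bound} for the two ends, multiply by $|m_e|\leq3\eta$, and apply Young's inequality. This gives
\begin{equation}\label{bond bound}
fm_e^2\leq C\eta\,\gamma_e+CfL(\rho_x^2+\rho_y^2)+Cf^3L^2\,\mathbf 1_{\{x\text{ or }y\text{ is not deep}\}}\,.
\end{equation}
If instead $y\notin U$, then $x\in\partial U$, and \eqref{transfer bound} gives $|\tau_{xy}|\leq Cfd_x+Cf\sqrt L\,\rho_x+Cf^2L$. There are at most $12N_b$ such bonds.

We insert these estimates and \eqref{sum of sites} into \eqref{splitting} and \eqref{reduction}. For $\eta$ small, $M$ large, and then $\lambda$ small, we obtain
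\begin{align*}
\sum_i\D(E_i)+\lambda|T|-Ne_\lambda\geq{}&c\sum_{x\in U}\rho_x^2+\frac12\sum_{e\subset U}\gamma_e+\big(cf^2-O(f^{2+})\big)N_f\\
&+\big(\lambda\theta-Cf^2L\big)N_b+\frac{\eps'}2(N-\#X)\,.
\end{align*}
All the coefficients are positive for small $\lambda$, which proves the inequality.

If equality holds, then all sets are round, all points are deep, and all $\rho_x$ and $\gamma_e$ vanish. By \eqref{bond bound}, all $m_e$ vanish. So every patch is congruent to the patch of $0\in Y_{\ell^*}$, by an isometry that carries $E_x$ to $E_*$. Neighboring patches share a star, so the whole family is congruent to $\E^\lambda$.
\end{proof}

\section{Proofs of Theorems \ref{main theorem}, \ref{cluster theorem} and \ref{expansion theorem}}\label{sec:proofs}

We first remove the assumption of almost minimality.

\begin{lemma}\label{cluster lemma}
For small $\lambda$, every cluster with $|S_0^c|<\infty$ satisfies
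\begin{equation}\label{cluster inequality}
\sum_{i=1}^N\D(S_i)+P(S_0)+\lambda|S_0^c|\geq Ne_\lambda\,.
\end{equation}
\end{lemma}

\begin{proof}
Intersecting $S_1,\dots,S_N$ and $S_0^c$ with large balls, we may assume that $S_0^c$ lies in a ball $B$. We then replace the cluster by a minimizer of the left side among clusters with $S_0^c\subset B$. By Lemma \ref{almost minimal lemma}, the sets $S_0,\dots,S_N$ are almost minimal.

Repeat $S_1,\dots,S_N$ along a sparse lattice of periods of $\E^\lambda$. Add those bubbles of a translate of $\E^\lambda$ whose centers are at distance greater than $2$ from every copy of $S_0^c$. Let $N'$ be the number of bubbles omitted per period. By averaging over translates and using \eqref{neighborhood}, we can arrange that
\[
N'V(\ell^*)\leq|S_0^c|+CP(S_0)\,.
\]
Theorem \ref{lower bound theorem} applies to the resulting family. After cancelling $e_\lambda=\D(E_*)+\lambda V(\ell^*)$ for each added bubble, it reads $\sum_i\D(S_i)+\lambda N'V(\ell^*)\geq Ne_\lambda$. This gives \eqref{cluster inequality} when $C\lambda\leq1$.
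\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}]
\textit{Step one}: Consider any periodic family of disjoint bounded sets of finite perimeter, with arbitrary volumes. Apply Lemma \ref{cluster lemma} to a block of $j^3$ periods, taking for $S_0^c$ an enclosing parallelepiped of volume $j^3|T|+O(j^2)$ and perimeter $O(j^2)$. Letting $j\to\infty$, we get
\begin{equation}\label{periodic inequality}
\sum_{i=1}^N\D(E_i)+\lambda|T|\geq Ne_\lambda\,.
\end{equation}
Suppose that equality holds. A modification of the family inside a ball can be repeated along a sparse sublattice, so by \eqref{periodic inequality} it cannot lower the sum of the $\D(E_i)$. By Lemma \ref{almost minimal lemma}, applied to the sets meeting a large ball, each $E_i$ is almost minimal. Theorem \ref{lower bound theorem} then shows that the family is congruent to $\E^\lambda$.

\medskip
\noindent\textit{Step two}: By step one, all minimizers of \eqref{symmetric problem} generate congruent foams, so they have the same value $V_\lambda:=V(\ell^*)$. Minimizers form compact families, and limits of minimizers are minimizers. Hence $\lambda\mapsto V_\lambda$ is continuous on an interval $(0,\lambda_0)$. By Theorem \ref{hex theorem}(i), $V_\lambda<V_0$, and $V_\lambda\to V_0$ as $\lambda\to0$. Since $\phi_0=1-\omega/V_0$, the liquid fractions $1-\omega/V_\lambda$ cover an interval $(\phi_1,\phi_0)$.

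For $\phi$ in this interval, take the smallest corresponding $\lambda$, and set $\E_\phi=\E^\lambda$ and $E_\phi=E_*$. A periodic foam with liquid fraction at most $\phi$ has $|T|\leq NV_\lambda$. So \eqref{periodic inequality} gives $\sum_iP(E_i)\geq NP(E_\phi)$. Equality here forces equality in \eqref{periodic inequality}, and then step one applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cluster theorem}]
A competitor in \eqref{cluster problem} has $|S_0^c|\leq N\omega+\delta=NV_\lambda$. The lower bound therefore follows from Lemma \ref{cluster lemma}.

For the upper bound, join to each bubble of $\E_\phi$ the liquid lying in the Voronoi cell of its center. The resulting sets are congruent, have volume $V_\lambda$, tile $\R^3$, and have uniformly bounded diameter and perimeter. Let $S_0^c$ be the union of the $N$ tiles whose centers are nearest to the origin, and let $S_1,\dots,S_N$ be their bubbles. Then $|G|=\delta$ and $P(S_0)\leq CN^{2/3}$.
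\end{proof}

\begin{proof}[Proof of Theorem \ref{expansion theorem}]
With the above choice of $\lambda$, we have $f=\sqrt2\lambda\to0$ as $\phi\uparrow\phi_0$. By \eqref{volume expansion} and Theorem \ref{hex theorem}(i),
\[
\frac{\phi_0-\phi}{1-\phi}=1-\frac{V_\lambda}{V_0}=\frac14\sum_kb_k+O(f^{1+})\,,\qquad P(E_\phi)-4\pi=e_\lambda-\lambda V_0+f\sum_kb_k+O(f^{2+})\,.
\]
The two expansions follow from \eqref{sum of b} and the formula for $e_\lambda$. The expansion of $\ell'-\ell''$ follows from $\ell_k^*=2-2b_k+O(f^{1+})$ and the two values of $\Sigma_k$. Eliminating $f$ and using $(1-\phi_0)^2=\pi^2/18$ gives the last assertion.
\end{proof}

\begin{thebibliography}{WWDH15}

\bibitem[BM98]{BM} K. Brakke and F. Morgan. Instability of the wet X soap film. \emph{J. Geom. Anal.}, 8:749--767, 1998.

\bibitem[Car17]{Car} M. Caroccia. Cheeger $N$-clusters. \emph{Calc. Var. Partial Differential Equations}, 56, Paper 30, 2017.

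\bibitem[CL12]{CL} M. Cicalese and G. P. Leonardi. A selection principle for the sharp quantitative isoperimetric inequality. \emph{Arch. Ration. Mech. Anal.}, 206:617--643, 2012.

\bibitem[FMP08]{FMP} N. Fusco, F. Maggi, and A. Pratelli. The sharp quantitative isoperimetric inequality. \emph{Ann. of Math.}, 168:941--980, 2008.

\bibitem[FT15]{FT} L. Flatley and F. Theil. Face-centered cubic crystallization of atomistic configurations. \emph{Arch. Ration. Mech. Anal.}, 218:363--416, 2015.

\bibitem[Fug89]{Fug} B. Fuglede. Stability in the isoperimetric problem for convex or nearly spherical domains in $\R^n$. \emph{Trans. Amer. Math. Soc.}, 314:619--638, 1989.

\bibitem[Hal01]{Hal01} T. C. Hales. The honeycomb conjecture. \emph{Discrete Comput. Geom.}, 25:1--22, 2001.

\bibitem[Hal05]{Hal05} T. C. Hales. A proof of the Kepler conjecture. \emph{Ann. of Math.}, 162:1065--1185, 2005.

\bibitem[Hal12]{Hal12} T. C. Hales. \emph{Dense Sphere Packings: A Blueprint for Formal Proofs}. Cambridge University Press, 2012.

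\bibitem[HF06]{HF} T. C. Hales and S. P. Ferguson. A formulation of the Kepler conjecture. \emph{Discrete Comput. Geom.}, 36:21--69, 2006.

\bibitem[HS26]{HS} T. Hales and L. Song. The truncated octahedral conjecture. arXiv:2609.00997, 2026.

\bibitem[KMS22]{KMS} D. King, F. Maggi, and S. Stuvard. Plateau's problem as a singular limit of capillarity problems. \emph{Comm. Pure Appl. Math.}, 75, 2022; arXiv:1907.00551.

\bibitem[LGL96]{LGL} M.-D. Lacasse, G. S. Grest, and D. Levine. Deformation of small compressed droplets. \emph{Phys. Rev. E}, 54:5436--5446, 1996.

\bibitem[Mag12]{Mag} F. Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge University Press, 2012.

\bibitem[MNR23]{MNR1} F. Maggi, M. Novack, and D. Restrepo. Plateau borders in soap films and Gauss' capillarity theory. arXiv:2310.20169, 2023.

\bibitem[MNR26]{MNR2} F. Maggi, M. Novack, and D. Restrepo. Wetting theorems in capillarity theory. arXiv:2610.19116, 2026.

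\bibitem[MW93]{MW} D. C. Morse and T. A. Witten. Droplet elasticity in weakly compressed emulsions. \emph{Europhys. Lett.}, 22:549--555, 1993.

\bibitem[Nov23]{Nov} M. Novack. Regularity for minimizers of a planar partitioning problem with cusps. arXiv:2305.11865, 2023.

\bibitem[The06]{The} F. Theil. A proof of crystallization in two dimensions. \emph{Comm. Math. Phys.}, 262:209--236, 2006.

\bibitem[Tho87]{Tho} W. Thomson (Lord Kelvin). On the division of space with minimum partitional area. \emph{Philos. Mag.}, 24:503--514, 1887.

\bibitem[Wel26]{Wel} J. Wellington. Isoperimetric clusters with a liquid phase. arXiv:2609.32145, 2026.

\bibitem[WH99]{WH} D. Weaire and S. Hutzler. \emph{The Physics of Foams}. Clarendon Press, 1999.

\bibitem[WP94]{WP} D. Weaire and R. Phelan. A counter-example to Kelvin's conjecture on minimal surfaces. \emph{Philos. Mag. Lett.}, 69:107--110, 1994.

\bibitem[WWDH15]{WWDH} D. Whyte, D. Weaire, W. Drenckhan, and S. Hutzler. The relative energy of fcc and hcp foams. \emph{Philos. Mag. Lett.}, 95:319--323, 2015.

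\bibitem[ZK79]{ZK} J. Zowe and S. Kurcyusz. Regularity and stability for the mathematical programming problem in Banach spaces. \emph{Appl. Math. Optim.}, 5:49--62, 1979.

\end{thebibliography}
\end{document}
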